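\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{algo}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\D}{\mathrm{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ht}{\widehat{\mathrm{H}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Multi-parameter persistence of semi-algebraic sets]{Multi-parameter persistent homology of semi-algebraic sets in all degrees}
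\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the persistence module over $\F$ of a closed semi-algebraic subset of $\R^k$ filtered by $p$ polynomials, in all homological degrees and with all its structure maps. For $s$ polynomials of degree at most $d$ the complexity is $(sd)^{O(kp)}$, which is optimal up to the constant in the exponent. The best previous bound, in degree $\ell$, had exponent $k^{O(\ell)}p^{O(1)}$. For bounded sets we also compute the decomposition of the module into indecomposables, and decide whether two such modules are isomorphic, with the same complexity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix an ordered domain $\D\subset\R$. A closed semi-algebraic subset of $\R^k$ defined by $s$ polynomials of degree at most $d$ has total Betti number at most $(sd)^{O(k)}$. The standard algorithm for triangulating it is doubly exponential in $k$ \cite{BPR}. In low homological degrees this gap has been narrowed: the homology up to degree $\ell$ can be computed with complexity $(sd)^{k^{O(\ell)}}$ \cite{Basu,BK2}.

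Basu and Karisani \cite{BK} obtained the same bound for the barcodes, up to degree $\ell$, of a closed and bounded set filtered by one polynomial. They asked for singly exponential algorithms in three further cases: all degrees, non-proper maps, and several filtration parameters. In the last case they also asked for an analogue of the finiteness of the barcode. We answer these questions together for homology with coefficients in $\F$. \emph{All homology groups in this paper have coefficients in $\F$.}

\subsection{Multi-parameter persistence}
Polynomials $P_1,\dots,P_p$ filter a set $S$ by the subsets
\[
S_y=\{x\in S\mid P_1(x)\le y_1,\dots,P_p(x)\le y_p\},\qquad y\in\R^p .
\]
The groups $\HH_i(S_y)$ and the maps induced by the inclusions $S_y\subset S_{y'}$ form a \emph{persistence module}. For $p=1$ the ranks of the maps determine the module. For $p\ge2$ they do not \cite{CZ}, so an algorithm for Betti numbers, however fast, is not enough. One needs the matrices of the maps, in bases chosen consistently over a continuum of parameters. The module need not be finitely presented, and the homology groups can have monodromy around loops of parameters.

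\subsection{Summary of the main contributions}
\begin{enumerate}[1.]
\item We realize the groups $\HH_*(S_y)$, for all $y$, as subquotients of \emph{one} explicit vector space with an involution. This is the middle homology of a complex hypersurface, and the involution is complex conjugation. As a consequence, a set of $(sd)^{O(k)}$ polynomials of degree $(sd)^{O(k)}$ cuts $\R^p$ into cells on which the groups are constant, with no monodromy.
\item We compute these subquotients by following vanishing cycles along a single path of polynomials. There is no recursion on the dimension, which is why the exponent is linear in $k$.
\item The subquotients do not remember the homological degree. We recover it, compatibly with all structure maps, from the Krull--Schmidt theorem.
\item We reduce an arbitrary closed formula to a single polynomial of degree $(sd)^{O(1)}$ in $O(k)$ variables, compatibly with the filtration.
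\end{enumerate}
Together these give the following result, stated informally.

\begin{theorem*}[cf.\ Theorems~\ref{thm:main} and \ref{thm:dec}]
The $p$-parameter persistence modules of a closed semi-algebraic subset of $\R^k$ can be computed in all degrees with complexity $(sd)^{O(kp)}$. If the set is bounded, so can their decompositions into indecomposable modules.
\end{theorem*}

Example~\ref{eg:lower} shows that the output can have size $(sd)^{\Omega(kp)}$. The method depends on the coefficient field $\F$. It does not settle the questions of \cite{BK} for rational coefficients, which are the ones used there.

\subsection{Definition of complexity}
As in \cite{BPR}, we count arithmetic operations and comparisons in $\D$. Our bounds also cover the operations on combinatorial data and on matrices over $\F$, except that the Boolean structure of the input formula is evaluated $(sd)^{O(k)}$ times at unit cost. All algorithms are deterministic. We allow division by integers, so we may assume $\mathbb{Q}\subset\D$.

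\subsection{Prior and related work}
The closest earlier work is by Banerjee and Basu \cite{BB}. For closed and bounded sets they describe and compute the $p$-parameter module in a fixed degree $\ell$, using the simplicial replacements of \cite{BK2}. Their description has complexity $(sd)^{k^{O(\ell)}p^{O(1)}}$. Their results hold over every real closed field and every coefficient field. We use their notion of description, and over $\R$ and $\F$ we lower its complexity to $(sd)^{O(k)}$ in all degrees. Qualitative finiteness theorems for such modules are due to Kashiwara and Schapira \cite{KS} and to Miller \cite{Miller}. The numerical algorithms of \cite{BCT} compute homology in all degrees, at a cost that depends on a condition number.

Our tools are classical. Smith theory for complex conjugation is basic in the topology of real varieties \cite{DK}, and its interplay with monodromy is studied in \cite{MP}. Vassiliev \cite{Vas} follows vanishing cycles combinatorially through deformations of real singularities. Picard--Lefschetz theory has been used to compute the homology and monodromy of complex hypersurfaces \cite{Esc,LPV}. Lemma~\ref{lem:start} is a form of Gabrielov's formula for sums of singularities \cite{Gab}. Lemma~\ref{lem:KS} is in the spirit of the uniqueness of gradings on indecomposable modules \cite{GG}. The passage from a polynomial with infinitesimal coefficients to its list of coefficients is borrowed from \cite{BK}.

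Section~\ref{sec:precise} states the results. Section~\ref{sec:math} contains the geometric constructions, and Section~\ref{sec:alg} the algorithms and the proofs of the theorems. Section~\ref{sec:open} lists open problems.

\section{Precise definitions and statements of the main results}\label{sec:precise}

\subsection{Semi-algebraic multi-filtrations}
Let $\mathcal P\subset\D[X_1,\dots,X_k]$ be finite. A \emph{$\mathcal P$-closed formula} is built with $\wedge$ and $\vee$ from atoms $h\ge0$ and $h\le0$, $h\in\mathcal P$. Throughout, $S\subset\R^k$ is defined by such a formula $\phi$, and $\bP=(P_1,\dots,P_p)$ is a tuple in $\D[X_1,\dots,X_k]$. We put $s=\card(\mathcal P)+p$, and $d\ge2$ bounds all the degrees. The set $S$ may be unbounded.

Order $\R^p$ coordinatewise. A \emph{module} is a functor from this poset to finite dimensional $\F$-vector spaces. We write $M_i(S,\bP)$ for the module $y\mapsto\HH_i(S_y)$.

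\subsection{Descriptions of modules}
Let $\mathcal Q\subset\D[Y_1,\dots,Y_p]$ be finite. A \emph{cell} is a connected component of the realization of a sign condition on $\mathcal Q$. A \emph{pair cell} is a connected component, contained in $\{(y,y')\mid y\le y'\}$, of the realization of a sign condition on
\[
\mathcal Q(Y)\cup\mathcal Q(Y')\cup\{Y_1'-Y_1,\dots,Y_p'-Y_p\}.
\]

\begin{definition}[cf.\ \cite{BB}]
A \emph{description} of a module $M$ consists of a set $\mathcal Q$, an integer $m_C$ for each cell $C$, and a matrix $A_E$ for each pair cell $E$. We require that there be isomorphisms $M(y)\cong\F^{m_C}$, for all $C$ and $y\in C$, under which $M(y\le y')$ has matrix $A_E$ whenever $(y,y')\in E$. Each cell and pair cell is specified by one of its points.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an algorithm that takes $\mathcal P$, $\phi$ and $\bP$ as input and computes descriptions of all the modules $M_i(S,\bP)$, $0\le i\le k$, with a common set $\mathcal Q$. Its complexity is $(sd)^{O(k(p+1))}$. The cardinality of $\mathcal Q$, the degrees of its elements and the integers $m_C$ are at most $(sd)^{O(k)}$. The pair cell containing a given point of $\D^{2p}$ can be located with complexity $(sd)^{O(k(p+1))}$.
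\end{theorem}

For $p=1$ the barcode lists the indecomposable summands of the module. The next theorem extends its finiteness and its computation to several parameters.

\begin{theorem}\label{thm:dec}
Let $S$ be bounded and $p\ge1$. Each $M_i(S,\bP)$ is a direct sum of at most $(sd)^{O(kp)}$ indecomposable modules, unique up to order and isomorphism. Descriptions of the summands can be computed with complexity $(sd)^{O(kp)}$. With the same complexity one can decide whether two such modules are isomorphic, and compute a basis of the space of morphisms between them.
\end{theorem}

\begin{example}[Optimality]\label{eg:lower}
Let $p\le d$ and $S=\{1,\dots,d\}^k\times\{1,\dots,p\}\subset\R^{k+1}$. This set is defined by one polynomial of degree $2d$. Let $L$ be an affine function mapping $\{1,\dots,d\}^k$ onto $\{1,\dots,d^k\}$. By interpolation in $j$, choose $P_i$ of degree at most $p$ with $P_i(x,j)=L(x)$ if $j=i$ and $P_i(x,j)=0$ otherwise, for $(x,j)\in S$. On $[0,d^k)^p$ we have $\dim\HH_0(S_y)=\sum_i\lfloor y_i\rfloor$. The half-open unit cubes in this region lie in distinct connected components of the level sets of $y\mapsto\dim\HH_0(S_y)$. So every description has at least $d^{kp}$ cells. Since $\mathcal Q$ has $O(\card\mathcal Q\cdot\deg\mathcal Q)^p$ cells, also $\card\mathcal Q\cdot\deg\mathcal Q=\Omega(d^k)$.
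\end{example}

\begin{remark}[Non-proper maps]
Let $p=1$, so that the cells are points and open intervals. The pairs $y<y'$ in one interval form a single pair cell. Its matrix is idempotent by functoriality and invertible by Hardt's triviality theorem, so it is the identity. Thus Theorem~\ref{thm:main} gives the whole barcode, with the open or closed type of every endpoint, without assuming that $P_1|_S$ is proper. A locally closed set $S\cap\{g\ne0\}$ is treated by passing to $\{(x,z)\mid x\in S,\ zg(x)=1\}$.
\end{remark}

\section{From filtrations to subspaces of a fixed vector space}\label{sec:math}

We first replace $S$ by a basic set, and then by a part of a sub-level set of one polynomial $f$. We then complexify $f$, and read the homology of its real sub-level sets from the action of conjugation on vanishing cycles.

\subsection{Small parameters and transport}
We use nine positive parameters $\eps_1,\dots,\eps_9$. A statement holds \emph{for small $\bar\eps$} if it holds for all sufficiently small $\eps_1$, all $\eps_2$ sufficiently small in terms of $\eps_1$, and so on. The thresholds may depend on points and paths that were fixed beforehand. The following facts are standard consequences of Hardt's theorem (see \cite[Chapter~5 and Lemma~16.17]{BPR}).

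\begin{lemma}\label{lem:small}
\begin{enumerate}[(a)]
\item Let $(X_\eps)_{\eps\ge0}$ be an increasing semi-algebraic family of compact sets with $X_0=\bigcap_{\eps>0}X_\eps$. Then $X_0\subset X_\eps$ induces an isomorphism in homology for small $\eps$.
\item If $g$ is a continuous semi-algebraic function on $X$, then $\{g\le t\}\subset X$ induces an isomorphism in homology for large $t$.
\end{enumerate}
\end{lemma}

If $(X_u)_{u\in[0,1]}$ is a locally trivial family, the inclusions of $X_0$ and $X_1$ in the total space define the \emph{transport} $\HH_*(X_0)\to\HH_*(X_1)$. Transport commutes with inclusions $X_u\subset X_u'$ of such families. Applying this to the constant family $X_0$ shows that the transport of an increasing family is the map induced by inclusion.

\subsection{Reduction to a basic set}
Put $\gamma=2^{-k-1}$. For $y\in\R^p$ define two points of $\R^{p+1}$,
\[
y^-=(\gamma-1,y)\ \le\ y^+=(-\gamma,y).
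\]

\begin{proposition}\label{prop:basic}
With complexity $(sd)^{O(k)}$ one can compute $(sd)^{O(1)}$ polynomials $R_j\in\D[\eps_1,\dots,\eps_4][Z_1,\dots,Z_n]$ of degree $(sd)^{O(1)}$, with $n=O(k)$ and $R_1=1-\eps_4|Z|^2$, which have the following property. Write $x$ for the first $k$ coordinates of $z\in\R^n$ and $w$ for the last. For $\xi=(\xi_0,y)\in\R^{p+1}$ let
\[
T_\xi=\{z\mid R_j(z)\ge0\text{ for all }j,\ \ -w\le\xi_0,\ \ \bP(x)\le y\}.
\]
Then for every finite $Y\subset\R^p$ and small $\bar\eps$ there are isomorphisms
\[
\HH_i(S_y)\cong\im\bigl(\HH_i(T_{y^-})\to\HH_i(T_{y^+})\bigr),\qquad y\in Y,
\]
that commute with the maps induced by inclusion.
\end{proposition}

\begin{proof}
Write the atoms of $\phi$ as $h_1\ge0,\dots,h_q\ge0$, where $q\le2s$. Let $\Phi:\{\pm1\}^q\to\{0,1\}$ be the monotone Boolean function expressed by $\phi$, with $+1$ meaning true. Let $B_1\subset\R^k$ be the ball $\eps_1|x|^2\le1$.

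\emph{Step 1: general position.} As in \cite[Chapter~13]{BPR}, let $d'\in\{d,d+1\}$ be even, and put
\[
H_j=1+\sum_{i=1}^k j^iX_i^{d'},\qquad g_j=h_j+\eps_2H_j .
\]
By the Vandermonde determinant, no $k+1$ of the homogenized $H_j$ have a common complex projective zero. So the resultant of any $k+1$ of the $g_j$ is a non-zero polynomial in $\eps_2$. For small $\eps_2$, at most $k$ of the $g_j$ therefore vanish at any point.

For $a=0,1,2$ let $S^a\subset B_1$ be defined by $\phi$ with $h_j+a\eps_2H_j$ in place of $h_j$. By Lemma~\ref{lem:small}, for $y\in Y$ and small $\bar\eps$ the inclusions
\begin{equation}\label{eq:thick}
S_y\supset S^0_y\subset S^1_y\subset S^2_y
\end{equation}
are isomorphisms in homology.

\emph{Step 2: hashing.} Let $\Omega\subset\{\pm1\}^q$ consist of the vectors that agree with some realizable sign condition on $(g_j)$ at all its non-zero entries. There are $(sd)^{O(k)}$ such sign conditions, each with at most $k$ zeros. Hence $\card\Omega\le(sd)^{O(k)}$, and $\Omega$ can be computed within this bound \cite[Theorem~13.22]{BPR}.

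View $\{\p m1\}^q$ as a vector space over $\F$. As long as the current quotient of this space has more than $(\card\Omega)^2$ elements, find a vector in it that is not a difference of two elements of the image of $\Omega$, and divide by that vector. The result is a linear map
\[
\omega\mapsto\Bigl(\prod_{j\in J_a}\omega_j\Bigr)_{1\le a\le\nu},\qquad \nu\le q,\quad 2^\nu\le(\card\Omega)^2,
\]
which is injective on $\Omega$. Choose $\Psi:\{\pm1\}^q\to\{0,1\}$ that factors through this map and equals $\Phi$ on $\Omega$. The Fourier expansion on $\{\pm1\}^\nu$ gives
\[
\Psi(\omega)=\sum_{\alpha\in\{0,1\}^\nu}c_\alpha\prod_{j\in J(\alpha)}\omega_j,\qquad c_\alpha\in2^{-\nu}\mathbb Z.
\]
Here $J(\alpha)$ is the set of $j$ for which $n_j(\alpha)=\card\{a\mid\alpha_a=1,\ j\in J_a\}$ is odd.

\emph{Step 3: smoothing.} Put $q_j=g_j^2+\eps_3$ and
\[
w(x)=\sum_\alpha c_\alpha\prod_{j\in J(\alpha)}\frac{g_j(x)}{\sqrt{q_j(x)}} .
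\]
Then $w(x)=\mathbb E\,\Psi(\omega)$, where the $\omega_j=\pm1$ are independent random signs with means $g_j(x)/\sqrt{q_j(x)}$. In what follows $o(1)$ refers to $\eps_3\to0$ and is uniform on $B_1$.

By compactness there is $\theta>0$ with the following property. For each $x\in B_1$ there is a realizable sign condition $\sigma$ such that $\sigma_jg_j(x)\ge\theta$ whenever $\sigma_j\ne0$. With probability $1-o(1)$ we have $\omega_j=\sigma_j$ for all these $j$, and then $\omega\in\Omega$. Therefore $w(x)=\mathbb E\,\Phi(\omega)+o(1)$.

Each $\omega_j$ equals the truth value of $g_j(x)\ge0$ with probability at least $1/2$, and for all but $k$ indices this probability is $1-o(1)$. Hence
\[
w\ge2^{-k}-o(1)\ \text{ on }S^1,\qquad w\le1-2^{-k}+o(1)\ \text{ on }B_1\setminus S^1 .
\]
If $h_j(x)\ge0$ then $g_j(x)\ge\eps_2$, and if $h_j(x)+2\eps_2H_j(x)<0$ then $g_j(x)<-\eps_2$. Since $\Phi$ is monotone, $w=1-o(1)$ on $S^0$ and $w=o(1)$ on $B_1\setminus S^2$. For small $\eps_3$ we conclude that, inside $B_1$,
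\[
S^0\ \subset\ A^-:=\{w\ge1-\gamma\}\ \subset\ S^1\ \subset\ A^+:=\{w\ge\gamma\}\ \subset\ S^2 .
\]
Intersect these sets with $\{\bP\le y\}$. By \eqref{eq:thick}, the map $\HH_i(A^-_y)\to\HH_i(S^1_y)$ is onto and $\HH_i(S^1_y)\to\HH_i(A^+_y)$ is injective. So the image of $\HH_i(A^-_y)$ in $\HH_i(A^+_y)$ is isomorphic to $\HH_i(S_y)$, naturally in $y\in Y$.

\emph{Step 4: the graph of $w$.} Let $r_a=\prod_{j\in J_a}\sqrt{q_j}>0$. Then
\begin{equation}\label{eq:w}
\prod_{j\in J(\alpha)}\frac{g_j}{\sqrt{q_j}}=\prod_{j\in J(\alpha)}g_j\cdot\prod_a r_a^{\alpha_a}\cdot\prod_jq_j^{-\lceil n_j(\alpha)/2\rceil}.
\end{equation}
Split the $r_a$ into $O(k)$ blocks of size at most $\lceil\log_2(sd)\rceil$. This is possible since $\nu=O(k\log(sd))$. For a block $r=(r_1,\dots,r_b)$, introduce a variable $U$ and set
\[
M(U)=\prod_{\varsigma}(U-\varsigma\cdot r),\qquad N_a(U)=\sum_\varsigma\varsigma_ar_a\prod_{\varsigma'\ne\varsigma}(U-\varsigma'\cdot r),
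\]
where $\varsigma,\varsigma'$ range over $\{\pm1\}^b$. These expressions are invariant under changing the sign of any member of the block. So they are polynomials in $(x,U)$, of degree $(sd)^{O(1)}$. They are computed in the algebra of rank $2^b$ obtained by adjoining $r_1,\dots,r_b$.

The polynomial $M$ has only real roots, and the largest, $\vartheta=r_1+\dots+r_b$, is simple. It is the unique solution of $M=0$, $M'\ge0$, $M''\ge0,\dots$, and it satisfies $M'(\vartheta)>0$ and $r_a=N_a(\vartheta)/M'(\vartheta)$. By \eqref{eq:w}, $w$ is a rational function of $x$ and of the roots $\vartheta$ of the blocks, with positive denominator. Its degree is $(sd)^{O(1)}$ because $\nu\le2s$.

Thus the graph over $B_1$ of the map formed by the roots $\vartheta$ and $w$ is a compact subset of $\R^{O(k)}$, defined by $(sd)^{O(1)}$ inequalities $R_j\ge0$. The inequality $R_1\ge0$ is redundant for small $\eps_4$. Projection identifies $T_{y^\pm}$ with $A^\pm_y$. All computations are on polynomials of degree $(sd)^{O(1)}$ in $O(k)$ variables.
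\end{proof}

\subsection{Reduction to one polynomial}
Let $L_1,L_2,\dots$ be the polynomials
\[
R_j+\eps_5,\qquad \xi_0+w+\eps_5,\qquad y_i-P_i+\eps_5 .
\]
Put $G_\xi=\prod_jL_j$ and $U_\xi=\{z\in\R^n\mid L_j(z)>0\text{ for all }j\}$. Let $e\ge4$ be the least even integer exceeding the degree of $G_\xi$ in $Z$. Define
\begin{equation}\label{eq:f}
\begin{gathered}
\varphi(z)=z^e-ez,\qquad a_i=e^{\,n-i},\qquad t=1/\eps_6,\\
f_\circ=1+\sum_{i=1}^na_i^e\bigl(\varphi(Z_i/a_i)+e-1\bigr),\qquad f_\xi=f_\circ-tG_\xi .
\end{gathered}
\end{equation}
Then $f_\circ\ge1$ on $\R^n$. For $c<1$ let
\[
X(\xi,c)=\{z\in\R^n\mid f_\xi(z)\le c\},\qquad X^+(\xi,c)=X(\xi,c)\cap U_\xi,
\]
and let $X^-(\xi,c)$ be the complement of $X^+(\xi,c)$ in $X(\xi,c)$.

\begin{lemma}\label{lem:plus}
\begin{enumerate}[(a)]
\item The sets $X^\pm(\xi,c)$ are compact. The decomposition into $X^+$ and $X^-$ is open and closed in the total space of the family over $\{(\xi,c)\mid c<1\}$.
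\item The set $X^+(\xi,c)$ increases with $\xi$ and with $c$.
\item For fixed $\xi$ and small $\bar\eps$, the inclusions $T_\xi\subset U_\xi\supset X^+(\xi,\eps_7)$ are isomorphisms in homology.
\end{enumerate}
\end{lemma}

\begin{proof}
On $X(\xi,c)$ we have $tG_\xi\ge1-c>0$, so no $L_j$ vanishes there. This gives (a). On $U_\xi$ all the factors $L_j$ are positive and non-decreasing in $\xi$, which gives (b).

The set $U_\xi$ is exhausted by the compact sets obtained from $T_\xi$ by relaxing each inequality by $\eta<\eps_5$. So the first part of (c) follows from Lemma~\ref{lem:small}(a). For the second part, $X^+(\xi,0)$ is the subset of $U_\xi$ where $f_\circ/G_\xi\le t$. Apply Lemma~\ref{lem:small}(b), and then Lemma~\ref{lem:small}(a) to $X^+(\xi,0)\subset X^+(\xi,\eps_7)$.
\end{proof}

\subsection{Vanishing cycles and conjugation}
Let $\mathcal E$ be the affine space of complex polynomials $Z_1^e+\dots+Z_n^e+g$ with $\deg g<e$. Each $f\in\mathcal E$ has $\mu=(e-1)^n$ critical points, counted with multiplicity. Call $f$ \emph{generic} if it has $\mu$ distinct critical values. The critical points of a generic $f$ are non-degenerate. We will see that $f_\circ$ is generic, so generic polynomials are dense in $\mathcal E$.

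Let $f$ range over a compact convex subset of $\mathcal E$, stable under conjugation. For large $|z|$ we have $|\nabla f|\ge\mathrm{const}\cdot|z|^{e-1}$. So all critical values lie in the interior of a square $\square=\{|\Re v|,|\Im v|\le\rho\}$. On the fibers over $\square$, Euler's identity gives $\sum z_i\partial_if=O(|z|^{e-1})$. At a point where such a fiber is tangent to a sphere centered at $0$, this sum would have modulus $|z||\nabla f|$. Hence these fibers are transverse to all large spheres.

Fix a large closed ball $B\subset\C^n$, and put $V(f,v)=B\cap f^{-1}(v)$. Enlarging the set of polynomials, $\rho$ or $B$ changes the spaces below only by homotopy equivalences, so we always take them large enough. This is the setting of Picard--Lefschetz theory, from which we use the following facts \cite[Chapters~1 and 2]{AGV}.

\begin{enumerate}[(PL1)]
\item The $V(f,v)$ form a locally trivial family over the pairs $(f,v)$ with $v$ a regular value of $f$. Consequently the reduced groups $\widetilde\HH_{n-1}(V(f,v))$, for all $f$ and all $v$ on the left edge of $\square$, are canonically identified with one space $\Lambda$. It carries the intersection form $\langle\ ,\ \rangle$.
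\item Let $f$ be generic. A path from a critical value to the left edge, avoiding the other critical values, determines a vanishing cycle $\delta\in\Lambda$. It is unchanged when $f$ and the path are deformed. The monodromy of the corresponding simple loop is the involution $T_\delta(x)=x+\langle x,\delta\rangle\delta$.
\item Let $f$ be generic. Let $\Delta\subset\square$ be a rectangle that contains the left edge and has no critical value on its boundary. Join the critical values in $\Delta$ to the left edge by disjoint paths in $\Delta$. Then, up to homotopy, $B\cap f^{-1}(\Delta)$ is obtained from $V(f,-\rho)$ by attaching one $n$-cell along each vanishing sphere. The space $B\cap f^{-1}(\square)$ is contractible, so for $\Delta=\square$ the vanishing cycles form a basis of $\Lambda$.
\end{enumerate}

For real $f$, conjugation acts on $V(f,-\rho)$. The real polynomials form a convex set, so the induced involution $\tau$ of $\Lambda$ does not depend on $f$.

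For generic $f$, the \emph{standard path} of a critical value $v_a$ runs horizontally to the left, with a small detour \emph{below} each critical value that it meets. Let $\delta_a(f)$ be its vanishing cycle. The standard paths can be pushed apart so as to be disjoint. Hence the $\delta_a(f)$ form a basis of $\Lambda$.

Call a pair $(f,c)$, with $c\in\R$, \emph{admissible} if no critical value of $f$ has real part $c$. For such a pair put $V=V(f,-\rho)$ and
\begin{gather*}
Z(f,c)=\{z\in B\mid f(z)\in\square,\ \Re f(z)\le c\},\\
F(f,c)=\ker\bigl(\Lambda\to\widetilde\HH_{n-1}(Z(f,c))\bigr).
\end{gather*}

\begin{lemma}\label{lem:F}
The homology of $(Z(f,c),V)$ is concentrated in degree $n$, and the boundary map identifies it with $F(f,c)$. The subspace $F(f,c)\subset\Lambda$ is locally constant on the set of admissible pairs. For generic $f$,
\begin{equation}\label{eq:F}
F(f,c)=\operatorname{span}\{\delta_a(f)\mid\Re v_a<c\}.
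\end{equation}
\end{lemma}

\begin{proof}
For generic $f$, the first and last assertions follow from (PL3). Over the admissible pairs, the $(Z(f,c),V)$ form a locally trivial family of compact manifolds with corners, by Ehresmann's theorem. This gives the second assertion, and extends the first to all admissible pairs.
\end{proof}

For a $\tau$-stable subspace $F\subset\Lambda$, put
\[
\Ht(F)=\ker(1+\tau|_F)\big/\im(1+\tau|_F).
\]

\begin{proposition}\label{prop:smith}
For each admissible pair $(f,c)$ with $f$ real there is an isomorphism
\[
\Theta:\bigoplus_i\HH_i(\{z\in\R^n\mid f(z)\le c\})\longrightarrow\Ht(F(f,c)),
\]
with the following properties.
\begin{enumerate}[(a)]
\item If $c<c'$, the inclusion of the real sub-level sets corresponds to the map induced by $F(f,c)\subset F(f,c')$.
\item Along a semi-algebraic path of real admissible pairs, transport corresponds to the identity of $\Ht(F)$. In particular, transport depends only on the endpoints of the path.
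\end{enumerate}
\end{proposition}

\begin{proof}
This is the localization theorem of Smith theory \cite[Chapter~VII, \S7]{Brown}; we recall the argument. Let $(Z,V)$ be a compact semi-algebraic pair with a semi-algebraic involution $\tau$ that has no fixed points in $V$. Suppose that the homology of the pair is concentrated in degree $n$.

Take an equivariant triangulation in which the fixed set $Z^\tau$ is a subcomplex and all other simplices are permuted freely. Give the total space of relative chains the differential $\partial+1+\tau$. Its homology is the equivariant Tate homology of the pair, which is functorial for equivariant maps. The chains of $Z^\tau$ form a subcomplex with homology $\bigoplus_i\HH_i(Z^\tau)$. The quotient is a bounded complex of free $\F[\tau]$-modules, so it is acyclic. On the other hand, the spectral sequence that begins with $\partial$ has a single row, and it gives $\Ht(\HH_n(Z,V))$. We obtain an isomorphism $\bigoplus_i\HH_i(Z^\tau)\cong\Ht(\HH_n(Z,V))$ that is natural for equivariant maps.

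Apply this to $(Z(f,c),V)$. The minimum of $f$ on $\R^n$ is a critical value, so it exceeds $-\rho$. Hence $V$ has no real point, and $Z(f,c)^\tau$ is the real sub-level set. Naturality gives (a). For (b), note that $c$ stays a regular value along the path, so the real sub-level sets form a locally trivial family. Now apply naturality to the inclusions of the two end fibers in the total space of the complex pairs.
\end{proof}

\subsection{Explicit formulas for the vanishing cycles}
Put $m=e-1$, which is odd, and $I=\{l\in\mathbb Z\mid|l|<m/2\}$. Define an $I\times I$ matrix $\Upsilon$ over $\F$ by
\[
\Upsilon(l,l')=1\iff l'=l,\ \text{ or }\ l'=l+1,\ \text{ or }\ (l'=l+2\text{ and $l$ is even}).
\]

\begin{lemma}\label{lem:start}
The critical values of $f_\circ$ have distinct imaginary parts. List them by increasing imaginary part, and index them by $I^n$ in lexicographic order. In the basis $\delta_l=\delta_l(f_\circ)$, the intersection form has matrix $\Upsilon^{\otimes n}+(\Upsilon^{\otimes n})^{\mathrm T}$, and $\tau\delta_l=\delta_{-l}$.
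\end{lemma}

\begin{proof}
The critical values of $\varphi$ are the numbers $-m\zeta$ with $\zeta^m=1$, that is,
\[
v_l=m\bigl((-1)^{l+1}\cos(\pi l/m)+\sqrt{-1}\,\sin(\pi l/m)\bigr),\qquad l\in I .
\]
Consecutive imaginary parts differ by at least $4/m$. Up to a real constant, the critical values of $f_\circ$ are the sums $\sum_ia_i^ev_{l_i}$. Since $2m/(e^e-1)<4/m$, their imaginary parts are ordered lexicographically. So the standard paths are horizontal rays, and conjugation maps the ray of $l$ to the ray of $-l$. This gives the formula for $\tau$.

\emph{One variable.} Over the disc $|v|<m$ the map $\varphi$ is a trivial covering. We name its sheets by the zeros of $\varphi$. On the segment from $0$ to $e^{1/m}\zeta$, the value of $\varphi$ runs from $0$ to $-m\zeta$ and back. So the cycle that vanishes at $v_l$ along a radius is $\gamma_l=[0]+[z_l]$, where the $z_l$ are the distinct non-zero zeros of $\varphi$. The monodromy around $v_l$ exchanges $0$ and $z_l$.

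Let $l<l'$, and join the horizontal rays of $v_l$ and $v_{l'}$ far to the left. The $v_j$ on the left half of the circle are those with $j$ even. So the resulting path is homotopic to one that stays in the disc, except for one excursion around each $v_j$ with $j$ even and $l<j<l'$. If there is no such $j$, the intersection number of the two vanishing cycles is $\langle\gamma_l,\gamma_{l'}\rangle=1$. Otherwise the first excursion turns $\gamma_l$ into $[z_j]+[z_l]$, the later ones fix this cycle, and the intersection number is $0$. In both cases it equals $\Upsilon(l,l')$.

For $\theta$ near $\pi$, let $\Gamma^\theta_l$ be the component, through the critical point, of the preimage under $\varphi$ of the ray from $v_l$ in direction $\theta$. For small $\eta>0$, the curves $\Gamma_l^\pi$ and $\Gamma_{l'}^{\pi+\eta}$ meet transversally in $\Upsilon(l,l')$ points modulo $2$. Indeed, for $l<l'$ the two rays cross once, far to the left. For $l>l'$ they are disjoint. For $l=l'$ the curves meet only at the critical point, at an angle $\eta/2$.

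\emph{Several variables.} For $l\in I^n$ let $\Gamma^\theta_l=\prod_ia_i\Gamma^\theta_{l_i}$. In suitable real coordinates $s_i$ on this product, $f_\circ$ equals its critical value plus $\exp(\sqrt{-1}\,\theta)\sum s_i^2$. So $\Gamma_l^\theta$ is the union of the vanishing spheres over the ray in direction $\theta$.

Let $l<l'$. The rays under $\Gamma^\pi_l$ and $\Gamma_{l'}^{\pi+\eta}$ cross once, far to the left. So $\Gamma^\pi_l\cap\Gamma_{l'}^{\pi+\eta}$ is the intersection, in one fiber, of two spheres representing $\delta_l$ and $\delta_{l'}$. It is also a product of transverse intersections of curves, and hence is transverse. Therefore $\langle\delta_l,\delta_{l'}\rangle=\prod_i\Upsilon(l_i,l_i')$. Finally, $\Upsilon^{\otimes n}$ is unitriangular, and a vanishing sphere has even self-intersection number.
\end{proof}

\begin{lemma}\label{lem:update}
Let $(f_u)$ be a path of generic polynomials, with continuous critical values $v_a(u)$. Let $J$ be an open interval with endpoint $u_0$ on which the signs of all the $\Im(v_a-v_b)$ are constant. Then each $\delta_a(f_u)$ has a constant value $\delta_a(J)$ on $J$, and
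\begin{equation}\label{eq:update}
\delta_a(J)=T_{b_1}\cdots T_{b_j}\,\delta_a(f_{u_0}),\qquad T_b=T_{\delta_b(f_{u_0})} .
\end{equation}
Here $b_1,\dots,b_j$ are, from left to right, the indices $b$ such that $v_b(u_0)$ lies on the horizontal ray to the left of $v_a(u_0)$ and $\Im v_b<\Im v_a$ on $J$. Conversely, \eqref{eq:update} determines the $\delta_a(f_{u_0})$ from the $\delta_a(J)$.
\end{lemma}

\begin{proof}
On $J$ the standard paths deform continuously. As $u\to u_0$, the standard path of $v_a$ deforms into the ray that passes above $v_{b_1},\dots,v_{b_j}$ and below the other critical values on it. Moving this path from above $v_{b_1}$ to below it changes it by the simple loop along the standard path of $v_{b_1}$. By (PL2), the vanishing cycle changes by $T_{b_1}$. Formula \eqref{eq:update} follows by induction on $j$. The $T_b$ are involutions, so the equations can be solved for the $\delta_a(f_{u_0})$ in order of increasing real part of $v_a(u_0)$.
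\end{proof}

\section{Algorithms and proofs of Theorems~\ref{thm:main} and \ref{thm:dec}}\label{sec:alg}

\subsection{Preliminaries}\label{subsec:prelim}
We use the following algorithms from \cite{BPR}.
\begin{itemize}
\item For $\Delta$ polynomials of degree at most $\Delta$ in $q$ variables, one computes with complexity $\Delta^{O(q)}$ a set of points meeting every connected component of every realizable sign condition. Each point is given by rational functions of one algebraic number of degree $\Delta^{O(q)}$ \cite[Theorem~13.22]{BPR}.
\item In a bounded number of variables, quantifier elimination and the description of connected components have polynomial complexity \cite[Chapters~14 and 16]{BPR}.
\end{itemize}

We run our algorithms over extensions of $\D$ by a \emph{bounded} number of parameters. Each parameter is an infinitesimal, the inverse of one, or a real root of a polynomial in the earlier parameters, given by its Thom encoding. Elements of such a ring are stored as polynomials in the parameters. An arithmetic operation or sign test then has cost polynomial in their degrees. In every step below, these degrees grow at most by a factor polynomial in the complexity bound of the step. So our bounds remain valid over these rings, and we do not mention the parameters in the analyses. A run makes finitely many sign tests. Hence a run with infinitesimal $\bar\eps$ has the same combinatorial output as the run with any small real $\bar\eps$.

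\subsection{Algorithm for computing vanishing cycles}
We write elements of $\Lambda$ in the basis of Lemma~\ref{lem:start}.

\begin{algo}[Vanishing cycles]\label{alg:van}\leavevmode

\noindent\textbf{Input:} A generic real $f\in\mathcal E$, a real number $c$, and $N\ge1$ real polynomials $L_j$ of degree less than $e$.

\noindent\textbf{Output:} The vectors $\delta_a(f)$, and the ordering of $c$ and the numbers $\Re v_a$. For each real critical point, its Morse index and the signs of the $L_j$ at it.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item Put $g_\lambda=f_\circ+\lambda(f-f_\circ)$. Compute the characteristic polynomial $\chi(\lambda,v)$ of multiplication by $g_\lambda$ on the Jacobian algebra of $g_\lambda$. Compute its discriminant $\mathrm{disc}(\lambda)$ with respect to $v$.
\item Find an integer $0\le\kappa\le\deg\mathrm{disc}$ such that $\mathrm{disc}$ has no zero on the arc $\lambda(u)=u+\sqrt{-1}\,\kappa u(1-u)$, $0\le u\le1$.
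\item Compute the connected components of $\{(u,v)\in[0,1]\times\C\mid\chi(\lambda(u),v)=0\}$. These are the graphs of the critical values $v_a(u)$. Partition $[0,1]$ into points and open intervals on which the signs of all $\Im(v_a-v_b)$ and $\Re(v_a-v_b)$ are constant.
\item Start from Lemma~\ref{lem:start} at $u=0$. Apply Lemma~\ref{lem:update}, alternately in its two directions, until $u=1$ is reached.
\item At each real critical point of $f$, determine the signs of the $L_j$ and of the coefficients of the characteristic polynomial of the Hessian. Obtain the index by Descartes' rule.
\end{enumerate}
\noindent\textbf{Complexity:} $Ne^{O(n)}$.
\end{algo}

\begin{proof}[Proof of correctness]
The roots of $\chi(\lambda,\cdot)$ are the critical values of $g_\lambda$, with multiplicities. So $g_\lambda$ is generic exactly when $\mathrm{disc}(\lambda)\ne0$, and this holds at $\lambda=0$ and $\lambda=1$. The arcs in Step~2 are disjoint except at their endpoints, so one of them avoids the zeros of $\mathrm{disc}$. Lemmas~\ref{lem:start} and \ref{lem:update} then justify Step~4.

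Since $f$ is real and generic, a critical point is real exactly when its value is real. The value of a polynomial $h$ at the critical point with value $v_a$ is $\chi_h(v_a)/\partial_v\chi(1,v_a)$. Here $\chi_h(v)$ is the trace of $h\cdot\operatorname{adj}(v-f)$, with $h$ and $f$ acting on the Jacobian algebra of $f$. So Step~5 consists of sign determinations in one variable.
\end{proof}

\begin{proof}[Complexity analysis]
The partial derivatives of $g_\lambda$ have leading terms $eZ_i^{e-1}$. So the monomials with all exponents at most $e-2$ form a basis of the Jacobian algebra. There are $e^{O(n)}$ monomials of degree at most $ne$. Their normal forms are computed in order of increasing degree, and have degree at most $ne$ in the coefficients of $g_\lambda$. This gives all the multiplication matrices. Thus $\chi$ has degree $e^{O(n)}$ and is computed with complexity $e^{O(n)}$. Steps~2 and 3 involve a bounded number of variables. Step~4 is linear algebra in dimension $\mu$, repeated $\mu^{O(1)}$ times.
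\end{proof}

\subsection{Recovering the homological degree}
The spaces $\Ht(F)$ mix all homological degrees, and they also mix $X^+$ with $X^-$. The next lemma separates these contributions.

\begin{lemma}\label{lem:KS}
Let $N=\bigoplus_\lambda N_\lambda$ be a finite dimensional representation over $\F$ of a finite quiver. Suppose that some arrows carry labels $\lambda$, and that:
\begin{enumerate}[(a)]
\item an arrow with label $\lambda$ is invertible in $N_{\lambda'}$ for all $\lambda'\ne\lambda$;
\item every vertex is the end of a path of labeled arrows that starts at a vertex where $N$ is zero.
\end{enumerate}
Given only $N$ and the labels, one can compute representations isomorphic to the $N_\lambda$ in polynomial time.
\end{lemma}

\begin{proof}
Decompose $N$ into indecomposables $I_j$. Over $\F$ this takes deterministic polynomial time \cite{CIK}. By the Krull--Schmidt theorem, the $I_j$ can be partitioned into classes whose sums are isomorphic to the $N_\lambda$. Each $I_j$ is non-zero at some vertex. By (b), some labeled arrow is not invertible in $I_j$. By (a), the label of any such arrow is the class of $I_j$. So the partition can be read off.
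\end{proof}

We now describe the quivers to which the lemma is applied. A \emph{node} is a pair $(\xi,c)$ such that $c<1$ and $(f_\xi,c)$ is admissible. It is \emph{generic} if $f_\xi$ is generic. To a node we attach the space
\[
N(\xi,c)=\bigoplus_{i}\bigl(\HH_i(X^+(\xi,c))\oplus\HH_i(X^-(\xi,c))\bigr),
\]
whose summands have the labels $(i,+)$ and $(i,-)$.

A \emph{move} from one node to another either raises $c$ with $\xi$ fixed, or follows a semi-algebraic path of nodes. It induces a map on $N$, by inclusion or by transport. This map preserves labels, by Lemma~\ref{lem:plus}(a). By Proposition~\ref{prop:smith}, $\Theta$ identifies it with the map on $\Ht$ induced by an inclusion, or an equality, of subspaces $F$. Hence, for a finite quiver of generic nodes and moves, Algorithm~\ref{alg:van} and \eqref{eq:F} compute the representation $N$, without its decomposition by labels.

\subsubsection{Tails}
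The \emph{tail} of a generic node $(\xi,c)$ is a chain of moves
\[
(\xi,c_0)\to(\xi,c_1)\to\dots\to(\xi,c).
\]
Here $c_0$ is below the real parts of all critical values of $f_\xi$, and each move crosses exactly one value of these real parts. Then $N(\xi,c_0)=0$, and each move crosses at most one real critical point.

If a move crosses no real critical point, it is invertible, and we label it arbitrarily. Suppose it crosses one, of index $i$. By Morse theory it attaches an $i$-cell to $X^+$ or to $X^-$, according to the signs of the $L_j$ at that point. If the map on $N$ is injective, only degree $i$ changes. Otherwise only degree $i-1$ changes. So the output of Algorithm~\ref{alg:van} determines a label for the move that satisfies Lemma~\ref{lem:KS}(a).

\subsubsection{Zigzags}
Let $v_1,\dots,v_\mu$ be the critical values of $f_\xi$, with multiplicities, and put
\begin{equation}\label{eq:W}
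W(\xi,c)=\prod_{a,b}(v_a+v_b-2c).
\end{equation}
This is a polynomial in $\xi,c,\eps_1,\dots,\eps_5,t$, and its leading coefficient in $c$ is a non-zero constant. The critical values are permuted by conjugation, so $W(\xi,c)\ne0$ implies that $(f_\xi,c)$ is admissible. For fixed $\xi$, the polynomial $f_\xi$ is generic for all but finitely many $t$, because $f_\circ$ is generic. Hence $(\xi,\eps_7)$ is a generic node for small $\bar\eps$.

Fix $\xi\le\xi'$, and write $[u,c]$ for the pair $(\xi+u(\xi'-\xi),c)$. For small $\bar\eps$, the value of $W$ at $[u,\eps_7]$ is a polynomial in $u$ that does not vanish at $0$ or $1$. For each of its roots $u\in(0,1)$, form the moves
\begin{equation}\label{eq:zig}
\begin{split}
[u-\eps_9,\eps_7]&\to[u-\eps_9,\eps_7+\eps_8]\\
&\to[u+\eps_9,\eps_7+\eps_8]\leftarrow[u+\eps_9,\eps_7].
\end{split}
\end{equation}
The middle move is a path of nodes, because $W$ does not vanish at $[u,\eps_7+\eps_8]$ and $\eps_9$ is small. Join these pieces to each other, and to $[0,\eps_7]$ and $[1,\eps_7]$, by paths at level $\eps_7$. We call the result the \emph{zigzag from $\xi$ to $\xi'$}. All its nodes are generic, since genericity holds at $u=0$ and therefore fails for only finitely many $u$.

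\begin{lemma}\label{lem:zig}
On the summands with label $(i,+)$, the backward moves of the zigzag are invertible. The composite along the zigzag is the map induced by the inclusion $X^+(\xi,\eps_7)\subset X^+(\xi',\eps_7)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:plus}(b), every move induces the inclusion map on $\HH_i(X^+)$. Consider the square of inclusions
\[
\begin{array}{ccc}
X^+[u,\eps_7+\eps_8]&\subset&X^+[u+\eps_9,\eps_7+\eps_8]\\
\cup&&\cup\\
X^+[u,\eps_7]&\subset&X^+[u+\eps_9,\eps_7].
\end{array}
\]
The left and bottom inclusions are isomorphisms in homology by Lemma~\ref{lem:small}(a). The top one is a transport. So the right one, which is the backward move in \eqref{eq:zig}, is an isomorphism too.
\end{proof}

\subsection{Computing the persistence modules}
Step~2 below must decide whether two points $y_1,y_2$ lie in the same connected component of a sign condition $\sigma$ in $q$ variables. We do this with the case $p=0$ of the algorithm itself, in which Step~2 is void and the output is the list of Betti numbers.

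Let $g$ be the product of the squares of the polynomials that do not vanish under $\sigma$. The realization of $\sigma$ is homeomorphic to the closed set $A\subset\R^{q+1}$ defined by $zg(y)=1$ and the non-strict version of $\sigma$. Let $\tilde y_1,\tilde y_2\in A$ be the lifts of the two points. They lie in the same component if and only if
\begin{equation}\label{eq:conn}
(A\times\{0\})\ \cup\ (\{\tilde y_1,\tilde y_2\}\times[0,1])\ \cup\ (\R^{q+1}\times\{1\})
\end{equation}
has the same number of components as $A$.

\begin{algo}[Multi-parameter persistence modules]\label{alg:main}\leavevmode

\noindent\textbf{Input:} $\mathcal P$, $\phi$ and $\bP$.

\noindent\textbf{Output:} Descriptions of the modules $M_i(S,\bP)$, $0\le i\le k$.

\noindent\textbf{Procedure:}
\begin{enumerate}[1.]
\item Compute $f_\xi$ by Proposition~\ref{prop:basic} and \eqref{eq:f}, and compute $W$. View $W(Y^-,\eps_7)$ and $W(Y^+,\eps_7)$ as polynomials in $\eps_1,\dots,\eps_5,t,\eps_7$. Let $\mathcal Q\subset\D[Y_1,\dots,Y_p]$ be the set of their coefficients.
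\item By sampling and \eqref{eq:conn}, find one point $y_C$ in each cell $C$ and one point $(y_E,y_E')$ in each pair cell $E$. Find the cells $C(E)\ni y_E$ and $C'(E)\ni y_E'$.
\item Form the following quiver. For each $C$, take the zigzag from $y_C^-$ to $y_C^+$. For each $E$, take in succession a move from $(y_{C(E)}^+,\eps_7)$ to $(y_E^+,\eps_7)$, the zigzag from $y_E^+$ to $(y_E')^+$, and a move from $((y_E')^+,\eps_7)$ to $(y^+_{C'(E)},\eps_7)$. Attach to every node its tail.
\item Compute the representation $\Ht(F)$ of this quiver, and the labels on the tails, by Algorithm~\ref{alg:van}.
\item By Lemma~\ref{lem:KS}, compute for each $i$ a representation isomorphic to the summand with label $(i,+)$. In it, let $\alpha_C$ and $\beta_E$ be the composites along the chains of moves attached to $C$ and to $E$ in Step~3.
\item Output $\mathcal Q$, the integers $m_C=\dim\im\alpha_C$, and the matrices $A_E$ of the restrictions $\beta_E:\im\alpha_{C(E)}\to\im\alpha_{C'(E)}$, in chosen bases of the spaces $\im\alpha_C$.
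\end{enumerate}
\noindent\textbf{Complexity:} $(sd)^{O(k(p+1))}$.
\end{algo}

\begin{proof}[Proof of correctness]
On a cell, the set of monomials that occur in $W(y^+,\eps_7)$ with non-zero coefficient is constant and non-empty. For small $\bar\eps$ one of them dominates the others, uniformly on any fixed compact path in the cell. The same holds for $y^-$. So every semi-algebraic path $y_u$ in a cell gives, for small $\bar\eps$, paths of nodes $(y_u^-,\eps_7)$ and $(y_u^+,\eps_7)$. In particular, the two extra moves for $E$ in Step~3 exist. Their paths need not be computed, because they induce the identity on $\Ht(F)$.

Fix $i$ and a finite set $Y\subset\R^p$ containing all the sample points. Join each $y\in Y$ to the sample point of its cell by a semi-algebraic path in that cell. Do the same for each pair $y\le y'$ of points of $Y$ in its pair cell. Choose real $\bar\eps$ small enough for these finitely many points and paths, and for the run of the algorithm.

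Write $K(\xi)=\HH_i(X^+(\xi,\eps_7))$. By Proposition~\ref{prop:basic} and Lemma~\ref{lem:plus}(c), the restriction of $M_i(S,\bP)$ to $Y$ is isomorphic to
\begin{equation}\label{eq:image}
y\longmapsto\im\bigl(K(y^-)\to K(y^+)\bigr),
\end{equation}
with the maps induced by inclusion. Step~5 returns the representation $\HH_i(X^+)$ of the quiver up to isomorphism. We may therefore identify the two. By Lemma~\ref{lem:zig}, its zigzags compose to the inclusion maps.

For $y\in Y\cap C$, let $\theta_y:K(y^+)\to K(y_C^+)$ be transport along a path in $C$. By Proposition~\ref{prop:smith}(b), it does not depend on the path. Transport commutes with the inclusions $X^+(y_u^-,\eps_7)\subset X^+(y_u^+,\eps_7)$. So $\theta_y$ maps the subspace \eqref{eq:image} onto $\im\alpha_C$.

Now let $y,y'\in Y$ with $(y,y')\in E$, and let $(y_u,y_u')$ be the chosen path from $(y,y')$ to $(y_E,y'_E)$ in $E$. Its two projections lie in $C(E)$ and $C'(E)$, and $X^+(y_u^+,\eps_7)\subset X^+((y_u')^+,\eps_7)$ for all $u$. Transport commutes with these inclusions and is independent of the path. Hence, writing $\iota$ for inclusion maps,
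\[
\theta_{y'}\circ\iota\circ\theta_y^{-1}=\theta_{y_E'}\circ\iota\circ\theta_{y_E}^{-1}=\beta_E .
\]
In particular, $\beta_E$ maps $\im\alpha_{C(E)}$ into $\im\alpha_{C'(E)}$.

We have shown that for every finite $Y$ there are isomorphisms $\HH_i(S_y)\cong\F^{m_C}$, $y\in Y$, under which the structure maps are the matrices $A_E$. The choice of $\bar\eps$ depended on $Y$, but the output does not. For each $Y$, these systems of isomorphisms form a finite non-empty set, and these sets form an inverse system under restriction. By compactness its limit is non-empty. An element of the limit is a system of isomorphisms on all of $\R^p$, as required.
\end{proof}

\begin{proof}[Complexity analysis]
We have $n=O(k)$ and $e=(sd)^{O(1)}$, so $\mu=(sd)^{O(k)}$. Let $\mathsf m$ be the matrix of multiplication by $f_\xi$ on its Jacobian algebra. Then $W=\det(\mathsf m\otimes1+1\otimes\mathsf m-2c)$. So $W$ has degree $(sd)^{O(k)}$ in $p+O(1)$ variables, and is computed with complexity $(sd)^{O(k(p+1))}$. Only seven parameters are eliminated in Step~1. Hence $\card\mathcal Q$ and $\deg\mathcal Q$ are at most $\Delta=(sd)^{O(k)}$. Also $m_C\le\mu$.

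Each zigzag has $\mu^{O(1)}$ nodes, tails included. For $p=0$ there is one cell and one pair cell, and Steps~3--6 cost $(sd)^{O(k)}$. This proves the bound for $p=0$.

Let $p\ge1$. Sampling gives $\Delta^{O(p)}$ points, of degree $\Delta^{O(p)}$. The sets \eqref{eq:conn} are defined by $\Delta^{O(1)}$ polynomials of degree $\Delta^{O(1)}$ in $O(p)$ variables. By the case $p=0$, each connectivity test costs $\Delta^{O(p)}$, and so does all of Step~2. The quiver has size $\Delta^{O(p)}$. Each call to Algorithm~\ref{alg:van} involves only one sample point, one root $u$, and $\bar\eps$ as parameters, so Section~\ref{subsec:prelim} applies. Steps~3--6 therefore cost $\Delta^{O(p)}=(sd)^{O(kp)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Algorithm~\ref{alg:main}. A given pair is located by testing it against the sample pairs, using \eqref{eq:conn}.
\end{proof}

\subsection{Decomposition and isomorphism}
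Let $\Gamma(\mathcal Q)$ be the finite quiver whose vertices are the cells, with one arrow $C(E)\to C'(E)$ for each pair cell $E$. A description with polynomials $\mathcal Q$ is a representation of $\Gamma(\mathcal Q)$. Put $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{lem:hom}
Let $M$ and $M'$ have descriptions with the same set $\mathcal Q$. Suppose that for each $y$ the map $M'(y\le y+\eta\mathbf 1)$ is injective for small $\eta>0$. Then the morphisms $M\to M'$ are exactly the morphisms between the two representations of $\Gamma(\mathcal Q)$.
\end{lemma}

\begin{proof}
A morphism of representations clearly gives a morphism of modules. Conversely, let $\psi$ be a morphism of modules, written in the bases of the descriptions. We must show that the matrix $\psi_y$ is constant on each cell $C$.

Let $y\in C$, and let $y'=y+\eta\mathbf 1$ with $\eta$ small. Every $x\in C$ close to $y$ can be joined to $y$ by a path in $C$ that stays strictly below $y'$ in all coordinates. So $(x,y')$ and $(y,y')$ lie in the same pair cell $E$, and
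\[
A_E'\psi_x=\psi_{y'}A_E=A_E'\psi_y .
\]
Since $A_E'$ is injective, $\psi_x=\psi_y$. Thus $\psi$ is locally constant on the connected set $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Since $S$ is compact, Lemma~\ref{lem:small}(a) shows that $M_i(S,\bP)$ satisfies the hypothesis on $M'$ in Lemma~\ref{lem:hom}. So do its direct summands.

Algorithm~\ref{alg:main} gives a representation of $\Gamma(\mathcal Q)$ of total dimension $(sd)^{O(kp)}$. Decompose it into indecomposables by \cite{CIK}. Each summand describes a direct summand of the module. By Lemma~\ref{lem:hom}, the two have the same endomorphism ring, which is local. So the summands of the module are indecomposable, and the decomposition is unique by the Krull--Schmidt theorem.

For two inputs, run Algorithm~\ref{alg:main} on both, using the union of the two sets $\mathcal Q$. Its correctness is unaffected by enlarging $\mathcal Q$. By Lemma~\ref{lem:hom}, the morphisms are the solutions of a linear system over $\F$ of size $(sd)^{O(kp)}$. Isomorphism of the two representations is decided in polynomial time by \cite{CIK}.
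\end{proof}

\section{Future work and open problems}\label{sec:open}
\begin{enumerate}[1.]
\item Does Theorem~\ref{thm:main} hold, with the same exponent, for other coefficient fields? Conjugation has order two, and Proposition~\ref{prop:smith} gives no information in other characteristics.
\item Lemma~\ref{lem:KS} recovers each homology module up to isomorphism. Can one compute, with the same complexity, the filtered chain complex up to quasi-isomorphism, or the cup products?
\item Can sets that are not locally closed be treated with an exponent linear in $k$? The usual compact approximations of such sets use an unbounded number of infinitesimals, while our analysis allows only a bounded number.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.
\bibitem{BB} A.~Banerjee and S.~Basu, \emph{Complexity and speed of semi-algebraic multi-persistence}, arXiv:2407.13586.
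\bibitem{Basu} S.~Basu, \emph{Computing the first few Betti numbers of semi-algebraic sets in single exponential time}, J. Symbolic Comput. \textbf{41} (2006).
\bibitem{BK2} S.~Basu and N.~Karisani, \emph{Efficient simplicial replacement of semi-algebraic sets}, arXiv:2009.13365.
\bibitem{BK} S.~Basu and N.~Karisani, \emph{Persistent homology of semi-algebraic sets}, arXiv:2202.09591.
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.
\bibitem{Brown} K.~S. Brown, \emph{Cohomology of groups}, Springer, 1982.
\bibitem{BCT} P.~B\"urgisser, F.~Cucker, and J.~Tonelli-Cueto, \emph{Computing the homology of semialgebraic sets I, II}, arXiv:1807.06435 and arXiv:1903.10710.
\bibitem{CZ} G.~Carlsson and A.~Zomorodian, \emph{The theory of multidimensional persistence}, Discrete Comput. Geom. \textbf{42} (2009).
\bibitem{CIK} A.~Chistov, G.~Ivanyos, and M.~Karpinski, \emph{Polynomial time algorithms for modules over finite dimensional algebras}, Proc. ISSAC 1997, 68--74.
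\bibitem{DK} A.~Degtyarev and V.~Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys \textbf{55} (2000).
\bibitem{Esc} M.~Escario, \emph{Discriminant method for the homological monodromy of tame polynomials}, arXiv:math/0602297.
\bibitem{Gab} A.~M. Gabrielov, \emph{Intersection matrices for certain singularities}, Funct. Anal. Appl. \textbf{7} (1973).
\bibitem{GG} R.~Gordon and E.~L. Green, \emph{Graded Artin algebras}, J. Algebra \textbf{76} (1982).
\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Persistent homology and microlocal sheaf theory}, J. Appl. Comput. Topol. \textbf{2} (2018).
\bibitem{LPV} P.~Lairez, E.~Pichon-Pharabod, and P.~Vanhove, \emph{Effective homology and periods of complex projective hypersurfaces}, Math. Comp. \textbf{93} (2024).
\bibitem{MP} C.~McCrory and A.~Parusi\'nski, \emph{Complex monodromy and the topology of real algebraic sets}, arXiv:alg-geom/9407011.
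\bibitem{Miller} E.~Miller, \emph{Homological algebra of modules over posets}, SIAM J. Appl. Algebra Geom. \textbf{9} (2025), 483--524.
\bibitem{Vas} V.~A. Vassiliev, \emph{Applied Picard--Lefschetz theory}, Amer. Math. Soc., 2002.
\end{thebibliography}
\end{document}
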